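\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\A}{A_\Gamma}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\POut}{\mathrm{SPOut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\Fi}{\mathrm{F}_\infty}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{teoInt}{Theorem}
\renewcommand{\theteoInt}{\Alph{teoInt}}
\newtheorem{corInt}[teoInt]{Corollary}
\theoremstyle{remark}
\newtheorem{ej}[teo]{Example}

\title{The $\ell^2$-Betti numbers of automorphism groups of right-angled Artin groups}
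\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all the $\ell^2$-Betti numbers of $\Aut(\A)$ and $\Out(\A)$ for every right-angled Artin group $\A$. The $\ell^2$-Poincar\'e polynomial of $\Out(\A)$ is the product of those of the factors of a Day--Wade subnormal series, and we determine each factor. The main step is a formula, as a finite sum over graphs, for the Foux\'e-Rabinovitch group of a free product that may have a free part and whose other factors act with a strong fundamental domain. As applications we characterize $\ell^2$-acyclicity, bound the degree of virtual fibrations and obtain the rational homology of the Whitehead poset of an arbitrary graph.
\end{abstract}

\maketitle

\section{Introduction}

When a group acts on a contractible complex, the cells with infinite abelian stabilizer contribute nothing to its $\ell^2$-homology. If there is a contractible strong fundamental domain $W$ and all stabilizers are free abelian, the $\ell^2$-Betti numbers can therefore be read from the subcomplex $W_\sing\subseteq W$ of cells with non-trivial stabilizer. Arguments of this kind were used by Davis and Leary \cite{DL} for Artin groups and by McCammond and Meier \cite{McM} for pure symmetric automorphisms of free groups. Ardaiz Gal\'e and Mart\'inez P\'erez \cite{AM} constructed such an action for the group $\POut(\A)$ of pure symmetric outer automorphisms of any right-angled Artin group (RAAG). In that case $W_\sing$ is the realization of the Whitehead poset $\Wh^0_\Gamma$.

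Recently, Ardaiz Gal\'e, Escart\'in Ferrer and Mart\'inez P\'erez \cite{AEM} proved that $W_\sing$ also decides whether the homological Sigma invariants of $\POut(\A)$ are dense or empty, and hence up to which degree this group fibers algebraically. They describe $|\Wh^0_\Gamma|$ for several classes of graphs, including trees.

The full group $\Out(\A)$ does not fit into this framework, and much less is known about its $\ell^2$-Betti numbers, which are the basic obstruction to virtual fibering. Escart\'in Ferrer \cite{Esc} treated the first $\ell^2$-Betti number and listed families for which all of them vanish. Gaboriau and No\^us \cite{GN} showed that the top one of $\Out(F_n)$ is positive. Fisher and Ng \cite{FN} showed that the $\ell^2$-Betti numbers of $\Out(\A)$ are rational. In this paper we compute them in all degrees and for all graphs.

We write $b_i(G)$ for the $i$-th $\ell^2$-Betti number of $G$, and put
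\[P_G(t)=\sum_i b_i(G)\,t^i.\]
The group $G$ is \emph{$\ell^2$-acyclic} if $P_G=0$. We say that a group $Q$ of type $\Fi$ is \emph{multiplicative} if $P_E=P_KP_Q$ for every extension $1\to K\to E\to Q\to1$ with $E$ residually finite and $K$ of type $\Fi$. Our building blocks are the groups satisfying the following special case of the hypothesis of \cite{AEM}.

\medskip
\noindent{\bf Hypothesis (*)}: $H$ acts admissibly on a contractible $CW$-complex $D$, the stabilizers are finitely generated free abelian, and some finite contractible subcomplex $W$ contains exactly one cell of each orbit.
\medskip

Let $G=G_1*\cdots*G_k*F_r$. The \emph{Foux\'e-Rabinovitch group} of this decomposition consists of the outer automorphisms that, for each $i$, have a representative restricting to the identity on $G_i$.

A \emph{$(k,r)$-graph} is a finite connected graph $\Delta$ of first Betti number $r$ with $k$ distinct vertices labeled $1,\dots,k$, of valences $\ell_1,\dots,\ell_k\geq1$, in which every unlabeled vertex $v$ has valence $|v|\geq 3$. Automorphisms act on half-edges and fix the labels. A \emph{forest} in $\Delta$ is a set of edges containing no cycle and no path between two different labeled vertices. Put
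\[\deg\Delta=\sum_{v\text{ unlabeled}}(|v|-2),\qquad \tau(\Delta)=\sum_{\Phi\text{ forest}}(-1)^{|\Phi|}.\]

\begin{teoInt}\label{teo:A}
Let $G=G_1*\cdots*G_k*F_r$ with $k\geq1$ and $(k,r)\neq(1,0)$. Assume that $1\neq G_i=Z_i\times H_i$, where $Z_i$ is finitely generated free abelian and $H_i$ has trivial center and satisfies Hypothesis \textup{(*)}. Then the Foux\'e-Rabinovitch group $Q$ is multiplicative, and
\begin{equation}\label{eq:FR}
P_Q(t)=\sum_{\Delta}\frac{\tau(\Delta)}{|\Aut\,\Delta|}\,(-t)^{\deg\Delta}\prod_{i=1}^kP_{H_i}(t)\,P_{G_i}(t)^{\ell_i-1},
\end{equation}
where $\Delta$ runs over the finitely many isomorphism classes of $(k,r)$-graphs, and $0^0=1$.
\end{teoInt}

Every non-trivial RAAG is allowed as a factor $G_i$, and then $P_{H_i}$ and $P_{G_i}$ are given by the homology of flag complexes (Example \ref{ej:RAAG}). At $t=-1$, formula \eqref{eq:FR} is an Euler characteristic count in the style of \cite{SV,JMM}. The content of the theorem is that it holds degree by degree, even though the factors may have $\ell^2$-homology in many degrees.

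Day and Wade \cite{DW} construct, by a recursion on $\Gamma$, a subnormal series of $\Out(\A)$ whose factors are finite, free abelian, general linear or Foux\'e-Rabinovitch groups. Their construction also covers the relative groups recalled in Section \ref{sec:RAAG}. Our main result is the following.

\begin{teoInt}\label{teo:B}
Let $\Gamma$ be any finite simplicial graph, and let $O$ be $\Out(\A)$ or a relative outer automorphism group of $\A$. Let $Q_1,\dots,Q_m$ be the factors of a Day--Wade series of $O$. Then $O$ is multiplicative and
\[P_O=P_{Q_1}\cdots P_{Q_m},\]
where $P_Q$ equals
\begin{itemize}
\item[(i)] $1/|Q|$ if $Q$ is finite,
\item[(ii)] $0$ if $Q$ is infinite abelian or $Q=\GL_n(\Z)$ with $n\geq3$,
\item[(iii)] $t/24$ if $Q=\GL_2(\Z)$,
\item[(iv)] $-\chi(\Out(F_n))\,t^{2n-3}$ if $Q=\Out(F_n)$ with $n\geq2$,
\item[(v)] the sum \eqref{eq:FR} for every other Foux\'e-Rabinovitch factor.
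\end{itemize}
Moreover, $P_{\Aut(\A)}=P_{\A/Z(\A)}\,P_{\Out(\A)}$.
\end{teoInt}

The values (i)--(iii) are classical. Whether (iv) holds was asked in \cite[Question 1.2]{GN}. We need it as an ingredient, so Section \ref{sec:free} contains a proof.

\begin{corInt}\label{cor:C}
With the same notation:
\begin{itemize}
\item[(i)] $O$ is $\ell^2$-acyclic if and only if some $Q_j$ is of one of the following kinds: an infinite abelian group; $\GL_n(\Z)$ with $n\geq3$; a group as in Theorem \ref{teo:A} with some $H_i$ $\ell^2$-acyclic, or with $k=1$ and $Z_1\neq1$.
\item[(ii)] If $t^d$ occurs in $P_{Q_1}\cdots P_{Q_m}$, then $\Sigma^d(O',\Z)=\emptyset$ for every subgroup $O'\leq O$ of finite index.
\item[(iii)] For $O=\POut(\A)$, the coefficient of $t^i$ in $P_{Q_1}\cdots P_{Q_m}$ is $\dim\widetilde H_{i-1}(|\Wh^0_\Gamma|,\Q)$.
\end{itemize}
\end{corInt}

Like the known computation of the virtual cohomological dimension \cite{DSW}, our answer is recursive in $\Gamma$ and not a closed formula. We work in characteristic zero throughout, so (iii) does not detect torsion in the homology of $|\Wh^0_\Gamma|$.

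{\bf Structure of the paper.} Section \ref{sec:prelim} collects the facts on $\ell^2$-Betti numbers that we use, and Section \ref{sec:ext} gives criteria for multiplicativity. Theorem \ref{teo:A} is proved in Section \ref{sec:FR}, and the factors $\Out(F_n)$ are treated in Section \ref{sec:free}. In Section \ref{sec:RAAG} we deduce Theorem \ref{teo:B} and Corollary \ref{cor:C} and work out an example.

\section{$\ell^2$-Betti numbers and some previous results}\label{sec:prelim}

All chain complexes are over $\Q$ and bounded below, and $C[j]$ denotes $C$ shifted up by $j$. Let $\U(E)$ be the algebra of operators affiliated to the von Neumann algebra of a countable group $E$. For a complex $C$ of $\Q E$-modules put
\[b_i(E;C)=\dim_{\U(E)}\mathrm{Tor}_i^{\Q E}(\U(E),C),\qquad P(E;C)=\sum_ib_i(E;C)\,t^i.\]
Thus $P_E=P(E;\Q)$. Complexes over a quotient of $E$ are regarded as complexes over $E$. The following facts can be found in \cite[Chapters 6--8]{Lueck}.
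\begin{itemize}
\item[(L1)] $P(E;C)$ is invariant under quasi-isomorphisms, and a finite filtration of $C$ gives a spectral sequence of $\U(E)$-modules. The dimension is additive on exact sequences.
\item[(L2)] $P(E;\Ind_H^EC)=P(H;C)$. If $H$ has finite index, then $P(H;C)=[E:H]\,P(E;C)$. Hence $P(E;V)=\dim V\cdot P_E$ if $V$ is a finite-dimensional representation with finite image.
\item[(L3)] $P_{E\times E'}=P_EP_{E'}$.
\item[(L4)] If $K\lhd E$ is of type $\Fi$ and $E/K$ is infinite, finitely generated and virtually abelian, then $P_E=0$.
\end{itemize}

A \emph{residual chain} is a decreasing sequence of normal subgroups of finite index with trivial intersection.

\begin{teo}[L\"uck \cite{LueckApp}, Boschheidgen--Jaikin-Zapirain \cite{BJ}]\label{teo:approx}
Let $Q$ be of type $\Fi$, let $(R_l)$ be a residual chain in $Q$ and let $V$ be a finite-dimensional $\Q Q$-module. Then
\[\lim_{l\to\infty}\frac{\dim H_p(R_l,V)}{[Q:R_l]}=\dim V\cdot b_p(Q).\]
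\end{teo}

Indeed, by \cite{LueckApp} the limit is the $p$-th $\ell^2$-Betti number of a free resolution of finite type twisted by $V$. By \cite{BJ}, for sofic groups this twisting multiplies the $\ell^2$-Betti numbers by $\dim V$.

\section{Extensions and actions with a strong fundamental domain}\label{sec:ext}

\begin{lem}\label{lem:closure}
Let $1\to Q_1\to Q\to Q_2\to1$ be exact, with $Q$ residually finite and $Q_1,Q_2$ multiplicative. Then $Q$ is multiplicative and $P_Q=P_{Q_1}P_{Q_2}$.
\end{lem}

\begin{proof}
Let $E$ be residually finite with $E/K=Q$ and $K$ of type $\Fi$. The preimage $K_1$ of $Q_1$ is residually finite and of type $\Fi$. So $P_E=P_{K_1}P_{Q_2}=P_KP_{Q_1}P_{Q_2}$. The case $K=1$ gives the value of $P_Q$.
\end{proof}

\begin{prop}\label{prop:single}
Let $Q$ be residually finite of type $\Fi$, and assume that $b_p(Q)=0$ for all $p\neq d$. Then $Q$ is multiplicative.
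\end{prop}

\begin{proof}
Let $\pi:E\to Q$ be an extension as in the definition, with kernel $K$. Choose residual chains $(E_j)$ in $E$ and $(R_l)$ in $Q$. Put $K_j=K\cap E_j$ and $V_{j,q}=H_q(K_j,\Q)$, a finite-dimensional representation of $\pi(E_j)$.

By Theorem \ref{teo:approx} for $\pi(E_j)$ and by (L2), there is an increasing sequence $l(j)$ such that the groups $Q_j=\pi(E_j)\cap R_{l(j)}$ satisfy
\[\Bigl|\frac{\dim H_p(Q_j,V_{j,q})}{[Q:Q_j]}-b_p(Q)\dim V_{j,q}\Bigr|<\frac1j\qquad\text{for }p,q\leq j.\]
The groups $E_j'=E_j\cap\pi^{-1}(R_{l(j)})$ form a residual chain in $E$, and $E_j'$ is an extension of $Q_j$ by $K_j$. Consider its Lyndon--Hochschild--Serre spectral sequence. By Theorem \ref{teo:approx} for $K$, the dimension of the $(p,q)$-term of the second page, divided by $[E:E_j']=[K:K_j][Q:Q_j]$, tends to $b_p(Q)b_q(K)$.

This limit is zero unless $p=d$. So the ranks of all differentials, divided by the index, tend to zero. Theorem \ref{teo:approx} for $E$ now gives $b_i(E)=b_d(Q)b_{i-d}(K)$.
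\end{proof}

If the quotient has $\ell^2$-homology in several degrees, this argument does not control the differentials. We then use actions of the quotient instead.

\begin{lem}\label{lem:cells}
Let $1\to K\to E\to Q\to1$ be exact with $K$ of type $\Fi$.
\begin{itemize}
\item[(i)] If $Q$ acts cocompactly on a $CW$-complex $Y$ and all cell stabilizers are infinite, finitely generated and virtually abelian, then $P(E;C_*(Y))=0$.
\item[(ii)] Let $\Lambda$ be a complex in degrees $0,\dots,d$ with homology only in degree $d$. Assume that each $\Lambda_p$ is a finite sum of modules $\Ind_F^QV$, with $F$ finite and $V$ finite-dimensional. Let $\chi_Q(\Lambda)$ be the sum of $(-1)^p\dim V/|F|$ over all these summands. Then
\[P(E;\Lambda)=(-t)^d\chi_Q(\Lambda)\,P_K,\]
and $\chi_Q(\Lambda)=0$ only if $\Lambda$ is acyclic.
\end{itemize}
\end{lem}

\begin{proof}
For (i), filter by skeleta and use (L1), (L2) and (L4).

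In (ii) the modules $\Lambda_p$ are finitely generated and projective over $\Q Q$. So the exact sequence
\[0\to H_d(\Lambda)\to\Lambda_d\to\cdots\to\Lambda_0\to0\]
splits, and $\Lambda$ is homotopy equivalent to $H_d(\Lambda)[d]$. By (L2) we have $P(E;\Ind_F^QV)=P_K\dim V/|F|$, and the formula follows by taking the alternating sum. Finally, $(-1)^d\chi_Q(\Lambda)$ is the dimension of $\U(Q)\otimes_{\Q Q}H_d(\Lambda)$. This is positive if the projective module $H_d(\Lambda)$ is not zero.
\end{proof}

The formula in the next statement is the one from \cite{DL}.

\begin{prop}\label{prop:star}
If $H$ satisfies Hypothesis \textup{(*)}, then $H$ is multiplicative and
\[P_H(t)=\sum_i\dim\widetilde H_i(W/W_\sing,\Q)\,t^i=\sum_i\dim\widetilde H_{i-1}(W_\sing,\Q)\,t^i.\]
\end{prop}

\begin{proof}
Let $D_\sing=H\cdot W_\sing$, and let $E/K=H$ with $K$ of type $\Fi$. By Lemma \ref{lem:cells}(i), $P_E=P(E;C_*(D,D_\sing))$. This complex is $\Q H\otimes C_*(W,W_\sing)$, and $P(E;\Q H)=P_K$.
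\end{proof}

\begin{ej}\label{ej:RAAG}
A RAAG $A_\Omega$ satisfies Hypothesis (*), using the coset complex of its clique subgroups; here $W_\sing$ is the flag complex of $\Omega$ (see \cite[Section 7]{AEM}). Let $\Omega'$ be obtained by deleting the vertices adjacent to all other vertices. Then $A_\Omega=Z(A_\Omega)\times A_{\Omega'}$ and $A_{\Omega'}$ has trivial center. So non-trivial RAAGs are allowed as factors in Theorem \ref{teo:A}.
\end{ej}

\section{Foux\'e-Rabinovitch groups of free products}\label{sec:FR}

In this section $G$ and $Q$ are as in Theorem \ref{teo:A}. We denote by $D_i$ and $W_i$ the complexes given by Hypothesis (*) for $H_i$, and we let $Z_i$ act trivially on $D_i$.

\subsection{The spine and its strata}
Consider the minimal simplicial $G$-trees with trivial edge stabilizers and no vertices of valence two, whose non-trivial vertex stabilizers are exactly the conjugates of the $G_i$. Let $\E$ be the poset of these trees up to equivariant isomorphism, with $T\geq T'$ if $T$ collapses onto $T'$. The following facts are due to Guirardel and Levitt \cite{GL}.
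\begin{itemize}
\item[(E1)] $|\E|$ is contractible. The map $T\mapsto G\backslash T$ identifies the $Q$-orbits in $\E$ with the isomorphism classes of $(k,r)$-graphs. The trees below $T$ correspond to the forests of $G\backslash T$.
\item[(E2)] The stabilizer of $T$ in $Q$ is an extension of $\Aut(G\backslash T)$ by the \emph{twist group} $\prod_iG_i^{\ell_i}/Z_i$, where $Z_i$ is embedded diagonally.
\end{itemize}
In particular $Q$ is of type $\Fi$. We write $\deg T=\deg(G\backslash T)$. Counting half-edges gives
\begin{equation}\label{eq:deg}
\deg T=2r+2k-2-\textstyle\sum_i\ell_i.
\end{equation}

Call an edge a \emph{leg} if it has a labeled endpoint. Collapsing a leg lowers the degree, and collapsing any other edge preserves it. Let $T^\flat$ be the result of collapsing all edges of $T$ that are not legs; this splitting need not belong to $\E$. A \emph{stratum} is the set of all trees with a given $T^\flat$.

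Let $\E_{\leq d}$ be the subposet of trees of degree at most $d$. Then
\[C_*(|\E_{\leq d}|,|\E_{\leq d-1}|)=\bigoplus_{\deg\cS=d}\Lambda(\cS),\]
where $\Lambda(\cS)$ is spanned by the chains $T_0>\cdots>T_p$ with $T_0$ in the stratum $\cS$.

\begin{lem}\label{lem:strata}
If $\deg\cS=d$, then $\Lambda(\cS)$ lives in degrees $0,\dots,d$ and has homology only in degree $d$.
\end{lem}

\begin{proof}
Every collapse lowers the number of unlabeled vertices, and this number is at most $d$. This gives the first claim.

The spine $\mathcal K$ of Auter space for $F_n$ is defined like $\E$, with one labeled vertex that carries the trivial group and is used as base point. It has a degree function and strata defined in the same way. The Degree Theorem of Hatcher and Vogtmann \cite[Corollary 3.2]{HV} says that $|\mathcal K_{\leq d}|$ is $(d-1)$-connected for all $d$. Here it does not matter whether separating edges or a univalent base point are allowed, because collapsing all separating edges is a poset retraction that does not raise the degree. So $H_j(|\mathcal K_{\leq d}|,|\mathcal K_{\leq d-1}|)=0$ for $j<d$, and the lemma holds for the strata of $\mathcal K$.

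Now return to $\cS$. Each unlabeled vertex of $G\backslash T^\flat$ has a free vertex group of some rank $g$ and some valence $s$. The trees in $\cS$ are obtained by blowing up these vertices into marked graphs of rank $g$ with $s$ legs attached, and the poset of such blow-ups depends only on $(g,s)$. A chain with top $T_0$ is a flag of forests in $G\backslash T_0$. These are exactly the ordinary forests of the graph obtained by identifying all the labeled vertices. Hence $\Lambda(\cS)$ is isomorphic to the complex of a stratum of $\mathcal K$, for $n=r+k-1$, with the same list of pairs $(g,s)$. That stratum also has degree $d$.
\end{proof}

\subsection{Blowing up the spine}
For $T\in\E$ let $\Dir_i(T)$ be the set of edges at the vertex fixed by $G_i$. It is a free $G_i$-set with $\ell_i$ orbits. Put
\[Y(T)=\prod_i\mathrm{Map}_{G_i}(\Dir_i(T),D_i)\cong\prod_iD_i^{\ell_i}.\]

Suppose that $T>T'$. An element of $\Dir_i(T')$ is an edge of $T$, and we send it to the first edge of the path in $T$ that goes from the vertex fixed by $G_i$ through that edge. This defines a $G_i$-map $\Dir_i(T')\to\Dir_i(T)$. It is surjective, because unlabeled vertices have valence at least three and each branch of a collapsed tree at a labeled vertex is finite. Precomposition gives a map $Y(T)\to Y(T')$, and $Y$ becomes a functor on $\E$. In coordinates these maps are products of diagonals and translations.

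An element of $Q$ has a representative that is the identity on $G_i$, and this representative is unique up to conjugation by $Z_i$. As $Z_i$ acts trivially on $D_i$, the functor $Y$ is $Q$-equivariant. The twist group acts on $Y(T)$ coordinatewise, through $\prod_iH_i^{\ell_i}$.

Call $T$ \emph{active} if $\ell_i=1$ whenever $Z_i\neq1$. Let $Y_\sing(T)$ be the set of points of $Y(T)$ with infinite stabilizer. If $T$ is not active, this is all of $Y(T)$. If $T$ is active, it consists of the points with some coordinate in $D_{i,\sing}$. These subcomplexes form a subfunctor, and we put $\overline Y=Y/Y_\sing$.

So $\overline Y(T)$ is a point if $T$ is not active. If $T$ is active, then
\begin{equation}\label{eq:wedge}
\overline Y(T)=\bigwedge_i(D_i/D_{i,\sing})^{\wedge\ell_i}
\end{equation}
is a wedge of copies of $U=\bigwedge_iU_i^{\wedge\ell_i}$, where $U_i=W_i/W_{i,\sing}$. The twist group permutes these copies simply transitively.

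\bigskip
\noindent{\sl Proof of Theorem \ref{teo:A}.}
Let $1\to K\to E\to Q\to1$ be any extension with $K$ of type $\Fi$. We show that $P_E$ is $P_K$ times the right-hand side of \eqref{eq:FR}. Taking $K=1$ then gives the formula, and multiplicativity follows.

\smallskip
\noindent\underline{Step 1}: removing the singular part. Let $S_*$ denote rational singular chains, and form the total complex
\[C(Y)=\bigoplus_{T_0>\cdots>T_p}S_*(Y(T_0))[p]\]
of the homotopy colimit. Since $|\E|$ and all the $Y(T)$ are contractible, $C(Y)$ is quasi-isomorphic to $\Q$.

Define $C(Y_\sing)$ in the same way and filter it by $p$. The stabilizer of a chain has finite index in that of $T_0$. By (E2), it acts cocompactly on $Y_\sing(T_0)$ with infinite, finitely generated, virtually abelian stabilizers. So $P(E;C(Y_\sing))=0$ by (L2) and Lemma \ref{lem:cells}(i). Therefore
\[P_E=P(E;\overline C),\]
where $\overline C$ is formed with the reduced chains of $\overline Y$.

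\smallskip
\noindent\underline{Step 2}: the graded pieces. Filter $\overline C$ by $\deg T_0$. On a stratum $\cS$ the functor $Y$ is canonically constant, because $\Dir_i(T)=\Dir_i(T^\flat)$. So the $d$-th graded piece is
\[\overline C^{(d)}=\bigoplus_{\deg\cS=d}\Lambda(\cS)\otimes\widetilde S_*(\overline Y(\cS)),\]
and only active strata contribute.

The stabilizer of a stratum together with one wedge summand $U$ acts on $U$ by permuting smash factors, hence through a finite group. Rational representations of finite groups are semisimple, so we may equivariantly replace $\widetilde S_*(U)$ by its homology. Thus $\overline C^{(d)}$ is quasi-isomorphic to $\bigoplus_j\Lambda^{d,j}[j]$, where
\[\Lambda^{d,j}=\bigoplus_{\deg\cS=d}\Lambda(\cS)\otimes\widetilde H_j(\overline Y(\cS)).\]

A pair formed by an active tree with quotient graph $\Delta$ and a wedge summand has a stabilizer of order $|\Aut\,\Delta|$, and there is one orbit of such pairs for each $\Delta$. With Lemma \ref{lem:strata}, this shows that Lemma \ref{lem:cells}(ii) applies to $\Lambda^{d,j}$.

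For a fixed forest $\Phi$, the sum of $(-1)^p$ over the flags $\emptyset=\Phi_0\subsetneq\cdots\subsetneq\Phi_p=\Phi$ is $(-1)^{|\Phi|}$. Also $\sum_j\dim\widetilde H_j(U)\,t^j=\prod_iP_{H_i}^{\ell_i}$ by Proposition \ref{prop:star}. Finally, $P_{G_i}$ equals $P_{H_i}$ if $Z_i=1$ and is zero otherwise, so the product in the next formula vanishes for graphs that are not active. We obtain
\begin{equation}\label{eq:graded}
P(E;\overline C^{(d)})=P_K\sum_{\deg\Delta=d}\frac{\tau(\Delta)}{|\Aut\,\Delta|}\,(-t)^d\prod_iP_{H_i}P_{G_i}^{\ell_i-1}.
\end{equation}

\smallskip
\noindent\underline{Step 3}: degeneration. It remains to show that the spectral sequence of this filtration has no non-zero differentials from the first page on. We separate its columns by eigenvalues, as is done with Adams operations in higher Hochschild homology \cite{Pir}.

Suppose that $Z_i=1$. Then $H_i\neq1$. So $W_{i,\sing}\neq\emptyset$, since otherwise $D_i$ would be a disjoint union of several copies of $W_i$. Hence $U_i$ has the homotopy type of a reduced suspension, and it has a pointed self-map $\psi_i$ that multiplies reduced homology by $2$. If $Z_i\neq1$, let $\psi_i$ be the identity.

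Extend $\psi_i$ equivariantly to $D_i/D_{i,\sing}=\bigvee_{H_i}U_i$, and apply it in each smash factor of \eqref{eq:wedge}. The resulting maps commute with translations, permutations of the factors and diagonals. So they define a $Q$-equivariant endomorphism $\psi$ of $\overline C$ that preserves the filtration.

On the homology of $U$, the map $\psi$ is multiplication by $2^{e}$ with $e=\sum_{Z_i=1}\ell_i$. By semisimplicity it is equivariantly chain homotopic to this scalar on $\widetilde S_*(U)$. For an active stratum of degree $d$, equation \eqref{eq:deg} gives
\[e=2r+2k-2-d-\#\{i\mid Z_i\neq1\}.\]
So $\psi$ acts on each column of the first page as a scalar, and different columns have different scalars. The differentials commute with $\psi$ and change the column, so they vanish. Adding \eqref{eq:graded} over $d$ finishes the proof.\qed

\bigskip

\begin{prop}\label{prop:acyclic}
The group $Q$ is $\ell^2$-acyclic if and only if some $H_i$ is $\ell^2$-acyclic, or $k=1$ and $Z_1\neq1$.
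\end{prop}

\begin{proof}
If some $P_{H_i}$ is zero, then so is \eqref{eq:FR}. If $k=1$ and $Z_1\neq1$, only the graphs with $\ell_1=1$ contribute. Adding or removing their unique leg is a sign-reversing involution on forests, so $\tau=0$.

Assume that neither condition holds. The polynomials \eqref{eq:graded} for $K=1$ have non-negative coefficients, so it is enough to find one that is not zero. If $k=1$, take $d=0$, where the only graph is a rose.

If $k\geq2$, take $d=2r+k-2$, so that all $\ell_i$ equal $1$. Then \eqref{eq:graded} equals $c\,t^d\prod_iP_{H_i}$, where $c$ depends only on $k$ and $r$. To see that $c\neq0$ we may assume that all $G_i$ are infinite cyclic, and we use the subgroup argument of \cite{GN}.

Suppose that $c=0$. By Lemma \ref{lem:cells}(ii) the pair $(|\E|,|\E_{\leq d-1}|)$ is $\Q$-acyclic, hence so is $|\E_{\leq d-1}|$. This complex has dimension less than $d$ and virtually abelian stabilizers. So $b_d$ vanishes for every subgroup of $Q$.

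Now consider the automorphisms that fix $B=G_1*G_2$ pointwise, conjugate each remaining $G_i$ by an element of $B$, and multiply each basis element of $F_r$ on both sides by elements of $B$. They form a subgroup $B^d\cong F_2^d$ of $Q$. Since $b_d(F_2^d)=1$, we have a contradiction.
\end{proof}

\begin{cor}\label{cor:r0}
If $r=0$, then $P_Q=\bigl((k-1)t+\sum_iP_{G_i}\bigr)^{k-2}\prod_iP_{H_i}$.
\end{cor}

\begin{proof}
By \eqref{eq:FR} and \eqref{eq:deg}, $P_Q=f(t,P_{G_1},\dots,P_{G_k})\prod_iP_{H_i}$, where $f$ is a homogeneous polynomial of degree $k-2$ that depends only on $k$. Jensen, McCammond and Meier \cite{JMM} proved that $\chi(Q)=\chi(G)^{k-2}\prod_i\chi(G_i/Z_i)$. Taking the $G_i$ to be non-abelian free groups, we get $f(-1,x_1,\dots,x_k)=(\sum_ix_i-(k-1))^{k-2}$ for all negative integers $x_i$. This determines $f$.
\end{proof}

\section{The factors $\Out(F_n)$}\label{sec:free}

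\begin{prop}\label{prop:free}
For $n\geq2$ we have $b_i(\Out(F_n))=0$ whenever $i\neq2n-3$.
\end{prop}

Vanishing above $2n-3$ follows from the action on the spine of Outer space \cite{CV}. Below that degree we filter sphere systems by a distinguished region, an idea that comes from \cite{HV} and from work of Br\"uck, Miller and Piterman \cite{BMP}. We then use a bar complex, as in \cite{MPW}.

\subsection{Rooted sphere systems}
Let $M_{g,s}$ be the connected sum of $g$ copies of $S^1\times S^2$ with $s$ open balls removed. A \emph{sphere system} is a possibly empty set of isotopy classes of disjoint spheres, none of which bounds a ball or is parallel to the boundary. Let $C(M_{g,s})$ be the augmented chain complex of the sphere complex, graded so that a system of $e$ spheres has degree $e$. We use the following facts (see \cite{Hat,RW,GL}).
\begin{itemize}
\item[(S1)] If $g\geq1$, then $C(M_{g,s})$ is acyclic.
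\item[(S2)] If $s\geq3$, then $C(M_{0,s})$ is the finite complex of trees with $s$ leaves, and it has homology only in degree $s-3$.
\item[(S3)] $\Out(F_n)$ acts on the systems in $M_{n,0}$, and $\Aut(F_n)$ on those in $M_{n,1}$. Suppose that one complementary region of a non-empty system is $M_{a,s}$ with $a\geq1$, and that all the others are simply connected. Then the stabilizer is commensurable with $O_{a,s}=F_a^{s-1}\rtimes\Aut(F_a)$.
\end{itemize}

A \emph{rooted system} is a system together with a complementary region, called its root. In $M_{n,1}$ the root must be the region that contains the boundary, while in $M_{n,0}$ it can be any region. For $\epsilon\in\{0,1\}$ let $R_{n,\epsilon}$ be the chain complex of rooted systems in $M_{n,\epsilon}$; when a sphere is deleted, the new root is the region containing the old one. So $R_{n,1}=C(M_{n,1})$. The systems whose root is not simply connected span a subcomplex $R^+_{n,\epsilon}$. It contains the copy of $\Q$ spanned by the empty system.

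Fix a root. A \emph{branch} is either a component $M_{g,s}$ of its complement, or a sphere that has the root on both sides. In the second case we put $(g,s)=(0,2)$.

Deleting a sphere that bounds the root increases the number $3g+s$ of the root, so this number defines a finite filtration. The graded complex is a direct sum over the possible roots. Each summand is the tensor product, over the branches, of the complexes $C(M_{g,s})[s]$, where a branch of type $(0,2)$ contributes $\Q[1]$. By (S1) and (S2):
\begin{itemize}
\item[(S4)] A summand is acyclic unless all its branches have $g=0$. In that case its homology is finite-dimensional and lies in degree $\sum_j(2s_j-3)$, and the stabilizer acts on it through a finite group. If the root has genus $a$, then $\sum_j(s_j-1)=n-a$.
\end{itemize}

\subsection{The bar complex}
Let $F$ be a non-trivial free group of rank $n$. Consider the graphs marked by $F$ with a base vertex whose complement is a union of trees, and with all other vertices of valence at least three. Let $\Theta(F)$ be the complex spanned by these graphs, oriented by an ordering of the edges and graded by the number of edges. The differential collapses the edges that are not loops.

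Taking dual graphs identifies $\Theta(F)$ with the subcomplex of $R_{n,1}/R_{n,1}^+$ spanned by the systems whose branches all have $g=0$. The inclusion is a quasi-isomorphism by (S4).

If $n\geq2$, the base vertex has valence at least three. Then the corresponding subcomplex of $R_{n,0}/R^+_{n,0}$ is the complex $\Theta(F)_N$ of coinvariants under the group $N$ of inner automorphisms, and its inclusion is again a quasi-isomorphism.

Wedging graphs at the base vertex is an associative product $\Theta(A)\otimes\Theta(A')\to\Theta(A*A')$. Form the bar complex
\[B(F)=\bigoplus_{q\geq1}\ \bigoplus_{F=A_1*\cdots*A_q}\Theta(A_1)\otimes\cdots\otimes\Theta(A_q)[q-1].\]
The inner sum is over ordered decompositions of $F$ into non-trivial subgroups. The terms with $q=1$ form the subcomplex $\Theta(F)$.

\begin{lem}\label{lem:bar}
For $n\geq2$, the complex $B(F)_N$ has homology only in degree $2n-1$.
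\end{lem}

\begin{proof}
A generator of $B(F)$ is a graph together with an ordered partition of its set of branches. Collapsing an edge at the base vertex increases the number $m$ of branches, so $m$ defines a finite filtration. The graded complex is a direct sum over the roots, and $N$ permutes the summands freely.

Each summand is the tensor product of two complexes. The first is the one in (S4), whose homology lies in degree $\sum_j(2s_j-3)=2n-m$. The second is the complex of ordered partitions of a set with $m$ elements. This is the shifted augmented chain complex of the barycentric subdivision of the boundary of an $(m-1)$-simplex, and its homology lies in degree $m-1$. So every summand has homology only in degree $2n-1$.
\end{proof}

\noindent{\sl Proof of Proposition \ref{prop:free}.}
Write $\nu(E;C)$ for the least $i$ with $b_i(E;C)\neq0$, or $\infty$ if there is none. Assume that the proposition holds in all ranks from $2$ to $n-1$. Then
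\begin{equation}\label{eq:ind}
\nu(O_{a,s};\Q)\geq2a-3+s\qquad\text{for }1\leq a<n\text{ and }s\geq1.
\end{equation}
For $a\geq2$ this follows from Proposition \ref{prop:single}, because $\Out(F_a)$ is residually finite and $O_{a,s}$ is a residually finite extension of it by $F_a^s$. For $a=1$ the group $O_{1,s}$ is virtually $\Z^{s-1}$.

\smallskip
\noindent\underline{Step 1}: roots of positive genus. Let $m\leq n$, and consider a summand as in (S4) of $R^+_{m,\epsilon}/\Q$ that is not acyclic. Its root has genus $1\leq a<m$. By (S3) and \eqref{eq:ind}, its orbit contributes only in degrees at least
\[2a-3+\epsilon+\sum_js_j+\sum_j(2s_j-3)=2a-3+\epsilon+3(m-a)\geq2m-2+\epsilon.\]
In particular,
\begin{equation}\label{eq:plus}
\nu(\Out(F_n);R^+_{n,0}/\Q)\geq2n-2.
\end{equation}

If $m<n$, the empty system in $M_{m,1}$ contributes in degrees at least $2m-2$, by \eqref{eq:ind}. So every graded piece of $R^+_{m,1}$ contributes in degrees at least $2m-2$. Since $R_{m,1}$ is acyclic, $\Theta(F_m)$ is quasi-isomorphic to $R^+_{m,1}[1]$.

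Now let $F_n=A_1*\cdots*A_q$ with $q\geq2$, and put $L=\prod_i\Aut(A_i)$. Tensoring the filtrations and applying (L2) and (L3) to the stabilizers gives
\begin{equation}\label{eq:product}
\nu\bigl(L;\Theta(A_1)\otimes\cdots\otimes\Theta(A_q)\bigr)\geq\sum_i(2\,\mathrm{rk}\,A_i-1)=2n-q.
\end{equation}

\smallskip
\noindent\underline{Step 2}: simply connected roots. Filter $B(F_n)_N/\Theta(F_n)_N$ by $q$. For $q\geq2$ the group $L$ embeds in $\Out(F_n)$, and the graded pieces are induced from the complexes in \eqref{eq:product}, shifted by $q-1$. So this quotient has $\nu\geq2n-1$. By Lemma \ref{lem:bar}, the same bound holds for $B(F_n)_N$. Hence $\nu(\Out(F_n);\Theta(F_n)_N)\geq2n-2$. Together with \eqref{eq:plus}, this gives
\[\nu(\Out(F_n);R_{n,0}/\Q)\geq2n-2.\]

\smallskip
\noindent\underline{Step 3}: forgetting the root. We use an Euler characteristic transfer. Give a region $\rho\cong M_{g,s}$ the weight $w(\rho)=2g-2+s$. When a sphere is deleted, the weight of the new region is the sum of the weights of the one or two regions that form it. So
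\[\sigma\mapsto\sum_\rho w(\rho)\,(\sigma,\rho)\]
is an equivariant chain map $C(M_{n,0})\to R_{n,0}$. Its composite with the map that forgets the root is multiplication by $2n-2\neq0$.

Thus $C(M_{n,0})/\Q$ is a retract of $R_{n,0}/\Q$. By (S1) it is quasi-isomorphic to $\Q[1]$. We conclude that $\nu(\Out(F_n);\Q)\geq2n-3$.\qed

\section{Automorphisms of right-angled Artin groups}\label{sec:RAAG}

A \emph{special subgroup} of $\A$ is one generated by a set of vertices. Let $\mathcal G$ and $\mathcal H$ be sets of special subgroups. The \emph{relative outer automorphism group} $\Out(\A;\mathcal G,\mathcal H^t)$ consists of the outer automorphisms that preserve the conjugacy class of each member of $\mathcal G$ and that, for each member of $\mathcal H$, have a representative fixing it pointwise.

\begin{teo}[Day--Wade {\cite[Theorem A]{DW}}]\label{teo:DW}
Every relative outer automorphism group $O$ of $\A$, including $\Out(\A)$, has a subnormal series $1=N_0\lhd N_1\lhd\cdots\lhd N_m=O$ in which each factor $Q_j=N_j/N_{j-1}$ is one of the following:
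\begin{itemize}
\item[(i)] a finite group or a finitely generated free abelian group,
\item[(ii)] $\GL_n(\Z)$ for some $n$,
\item[(iii)] the Foux\'e-Rabinovitch group of a decomposition $A_\Omega=A_{\Omega_1}*\cdots*A_{\Omega_k}*F_r$ of a special subgroup, where the $A_{\Omega_i}$ are special subgroups and $k,r\geq0$.
\end{itemize}
\end{teo}

\noindent{\sl Proof of Theorem \ref{teo:B}.}
The group $\Out(\A)$ is residually finite \cite{ChV}, hence so is each $N_j$. We check that each factor is multiplicative and has the stated polynomial.

The groups in (i) and (ii) of Theorem \ref{teo:DW} are residually finite of type $\Fi$, and their $\ell^2$-Betti numbers are the ones listed in Theorem \ref{teo:B} (for $\GL_n(\Z)$ see \cite[Section 1.1]{GN}). Each of them has $\ell^2$-homology in at most one degree, so Proposition \ref{prop:single} applies.

Consider a factor as in (iii). If $k=0$, it is finite or it is $\Out(F_r)$ with $r\geq2$. In the second case Propositions \ref{prop:free} and \ref{prop:single} show that it is multiplicative, and its only possibly non-zero $\ell^2$-Betti number is determined by the Euler characteristic. If $(k,r)=(1,0)$, the factor is trivial. In all other cases Theorem \ref{teo:A} applies, by Example \ref{ej:RAAG}.

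By Lemma \ref{lem:closure} and induction on $j$, each $N_j$ is multiplicative and $P_{N_j}=P_{Q_1}\cdots P_{Q_j}$.

Finally, $\Aut(\A)$ is residually finite, being the automorphism group of a finitely generated residually finite group. It is an extension of the multiplicative group $\Out(\A)$ by the RAAG $\A/Z(\A)$, which gives the last formula.\qed

\bigskip
\noindent{\sl Proof of Corollary \ref{cor:C}.}
A product of polynomials is zero exactly when one of them is zero. So (i) follows from Theorem \ref{teo:B}, Proposition \ref{prop:acyclic} and the positivity of $b_{2n-3}(\Out(F_n))$ \cite[Theorem 1.1]{GN}.

In (ii) we have $b_d(O')\neq0$ by (L2). Hughes and Kielak \cite{HK} proved that for a group of type $\mathrm{FP}_d(\Q)$ this forces $\Sigma^d(O',\Q)=\emptyset$, and $\Sigma^d(O',\Z)\subseteq\Sigma^d(O',\Q)$.

For (iii), note that $\POut(\A)=\Out(\A;\emptyset,\mathcal H^t)$, where $\mathcal H$ is the set of cyclic subgroups generated by the vertices. By \cite{AM} (see also \cite[Section 5]{AEM}), this group satisfies Hypothesis (*) with $W_\sing=|\Wh^0_\Gamma|$. Now compare Proposition \ref{prop:star} with Theorem \ref{teo:B}.\qed

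\begin{ej}
Let $G_1$ be a non-trivial RAAG with trivial center, put $p=P_{G_1}$, and let $G=G_1*F_2$. A $(1,2)$-graph with a separating edge has $\tau=0$. There are four other graphs:
\[\begin{array}{l|cccc}
\Delta&\ell_1&\deg\Delta&\tau(\Delta)&|\Aut\,\Delta|\\ \hline
\text{rose}&4&0&1&8\\
\text{theta graph, labeled at a trivalent vertex}&3&1&-2&6\\
\text{theta graph, labeled inside an edge}&2&2&2&4\\
\text{figure eight, labeled inside an edge}&2&2&-1&4
\end{array}\]
So the Foux\'e-Rabinovitch group has
\[P_Q=\tfrac18p^4+\tfrac13tp^3+\tfrac14t^2p^2.\]
As a check, the formal substitution $p=1$, $t=-1$ gives $\chi(\Aut(F_2))=1/24$.

Now let $\Gamma$ be the disjoint union of a pentagon and two isolated vertices, and let $G_1$ be the RAAG of the pentagon. Then $p=t^2$, and $\Out(\A)/Q\cong\Out(G_1)$ has order $320$. Hence the non-zero $\ell^2$-Betti numbers of $\Out(\A)$ are
\[b_6=\tfrac1{1280},\qquad b_7=\tfrac1{960},\qquad b_8=\tfrac1{2560}.\]
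\end{ej}

\begin{thebibliography}{99}

\bibitem{AEM} P. Ardaiz Gal\'e, M. Escart\'in Ferrer and C. Mart\'inez P\'erez, \emph{Actions with a strong fundamental domain and Sigma invariants of groups}, arXiv:2606.26033.

\bibitem{AM} P. Ardaiz Gal\'e and C. Mart\'inez P\'erez, \emph{The McCullough--Miller complex for right angled Artin groups}, preprint.

\bibitem{BJ} J. Boschheidgen and A. Jaikin-Zapirain, \emph{Twisted $L^2$-Betti numbers of sofic groups}, arXiv:2201.03268.

\bibitem{BMP} B. Br\"uck, J. Miller and K. I. Piterman, \emph{An analogue of Rognes' connectivity conjecture for free groups}, arXiv:2512.19128.

\bibitem{ChV} R. Charney and K. Vogtmann, \emph{Subgroups and quotients of automorphism groups of RAAGs}, Proc. Sympos. Pure Math. 82 (2011).

\bibitem{CV} M. Culler and K. Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986).

\bibitem{DL} M. W. Davis and I. J. Leary, \emph{The $\ell^2$-cohomology of Artin groups}, J. London Math. Soc. 68 (2003).

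\bibitem{DSW} M. B. Day, A. W. Sale and R. D. Wade, \emph{Calculating the virtual cohomological dimension of the automorphism group of a RAAG}, Bull. London Math. Soc. 53 (2021).

\bibitem{DW} M. B. Day and R. D. Wade, \emph{Relative automorphism groups of right-angled Artin groups}, J. Topol. 12 (2019).

\bibitem{Esc} M. Escart\'in Ferrer, \emph{On the $\ell^2$-Betti numbers and algebraic fibring of the (outer) automorphism group of a right-angled Artin group}, arXiv:2509.06587.

\bibitem{FN} S. P. Fisher and A. Ng, \emph{Outer automorphism groups and the Atiyah Conjecture}, arXiv:2606.19606.

\bibitem{GN} D. Gaboriau and C. No\^us, \emph{On the top-dimensional $\ell^2$-Betti numbers}, arXiv:1909.01633.

\bibitem{GL} V. Guirardel and G. Levitt, \emph{The outer space of a free product}, Proc. London Math. Soc. 94 (2007).

\bibitem{Hat} A. Hatcher, \emph{Homological stability for automorphism groups of free groups}, Comment. Math. Helv. 70 (1995).

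\bibitem{HV} A. Hatcher and K. Vogtmann, \emph{Cerf theory for graphs}, J. London Math. Soc. 58 (1998).

\bibitem{HK} S. Hughes and D. Kielak, \emph{BNSR invariants and $\ell^2$-homology}, arXiv:2401.05545.

\bibitem{JMM} C. Jensen, J. McCammond and J. Meier, \emph{The Euler characteristic of the Whitehead automorphism group of a free product}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{LueckApp} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem{Lueck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{McM} J. McCammond and J. Meier, \emph{The hypertree poset and the $\ell^2$-Betti numbers of the motion group of the trivial link}, Math. Ann. 328 (2004).

\bibitem{MPW} J. Miller, P. Patzt and J. C. H. Wilson, \emph{On rank filtrations of algebraic $K$-theory and Steinberg modules}, arXiv:2303.00245.

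\bibitem{Pir} T. Pirashvili, \emph{Hodge decomposition for higher order Hochschild homology}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).

\bibitem{RW} A. Robinson and S. Whitehouse, \emph{The tree representation of $\Sigma_{n+1}$}, J. Pure Appl. Algebra 111 (1996).

\bibitem{SV} J. Smillie and K. Vogtmann, \emph{A generating function for the Euler characteristic of $\Out(F_n)$}, J. Pure Appl. Algebra 44 (1987).

\end{thebibliography}

\end{document}
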